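# Relations among the zeros of quadratic twists of an elliptic curve over a fixed function field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a finite field $\mathbb F_q$ of characteristic at least $5$, and an elliptic curve over $\mathbb F_q(t)$ whose $2$-division field has geometric Galois group $S_3$. For every $k$, we prove that for 100% of its quadratic twists the angles $\theta_i$ of the zeros not forced by the functional equation satisfy no relation $\sum a_i\theta_i\in\mathbb Q\pi$ with integers $a_i$ and $0<\sum|a_i|\le k$. Hence almost every twist has only simple zeros and has the least possible rank over all constant field extensions at once. Its rank over $\overline{\mathbb F}_q(t)$ is at most $2$, and the $k$-th power of its elliptic surface satisfies the Tate conjecture. The proof rests on a $2$-adic equidistribution theorem for Frobenius in which $q$ is fixed.

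## 1. Background

### 1.1 Elliptic curves

Let $q$ be a fixed power of a prime $p\ge5$, and let $E:y^2=f(x)$ be an elliptic curve over $\mathbb F_q(t)$. We assume throughout:

**(H)** The cubic $f$ has Galois group $S_3$ over $\overline{\mathbb F}_q(t)$.

This is the generic case. An example is $y^2=x^3+x+t$.

Let $S$ consist of $\infty$ and the places of bad reduction. Let $\mathcal H_N^*$ be the set of monic square-free polynomials of degree $N$ that are prime to $S$, so that $|\mathcal H_N^*|\asymp q^N$. The twist of $E$ by $D$ is $E_D:Dy^2=f(x)$. Implied constants may depend on $E$, $q$ and the integer $k$ of Theorem 2.1. We take $N$ large and put $\mathcal L=\log N$.

### 1.2 $L$-functions

For $D\in\mathcal H_N^*$ we have $L(E_D,u)=\det(1-qu\Theta_D)$, where $\Theta_D\in O(M)$ and $M=2N+O(1)$. The sign of the functional equation is $\epsilon_D=\det(-\Theta_D)$.

An orthogonal matrix $\Theta$ has the eigenvalue $1$ if $\det(-\Theta)=-1$, and the eigenvalue $-1$ if $\det\Theta=-1$. We call these eigenvalues *forced*. With $r_+=(1-\epsilon_D)/2$ and $r_-=(1-(-1)^M\epsilon_D)/2$, write
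$$L(E_D,u)=(1-qu)^{r_+}(1+qu)^{r_-}\prod_{i=1}^m(1-q\alpha_iu)(1-q\alpha_i^{-1}u),\qquad \alpha_i=e^{\sqrt{-1}\,\theta_i}.$$
A *relation* is a nonzero vector $(a_i)\in\mathbb Z^m$ such that $\prod\alpha_i^{a_i}$ is a root of unity. Its *length* is $\sum|a_i|$.

Let $U\subset\mathbb P^1$ be a dense open set on which $E_D$ has good reduction, and let $\overline U$ be its base change to $\overline{\mathbb F}_q$. The eigenvalues of $\Theta_D$ are those of the arithmetic Frobenius $g$ on the image of
$$H^1_c(\overline U,V_2E_D)\to H^1(\overline U,V_2E_D).\tag{1.1}$$
See [Ka] and [Ul] for these facts.

### 1.3 Residues

Fix an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_2$. The *residue* of an eigenvalue is its image in $\overline{\mathbb F}_2^\times$. The *degree* of a residue is its degree over $\mathbb F_2$. A relation of length $j$ involves a product of $j$ eigenvalues, and we call their residues the residues of the relation.

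Let $U_D$ be the complement of $S$ and of the primes dividing $D$. By (H), the module $H^1(\overline U_D,T_2E_D)$ is free, with reduction $H^1(\overline U_D,E[2])$. Let $\Psi_D$ be the characteristic polynomial of $g$ on this reduction. The residues of the eigenvalues, counted with multiplicity, are among the roots of $\Psi_D$. The Gysin sequence gives
$$\Psi_D(z)=\Psi_1(z)\prod_{P\mid D}\det\big(z^{\deg P}-\mathrm{Frob}_P\mid E[2]\big).\tag{1.2}$$
So $\Psi_D$ depends only on the *type* of $D$, by which we mean the multiset of pairs $(\deg P,\text{ class of }\mathrm{Frob}_P\text{ in }S_3)$ for $P\mid D$. We write $\mu$ for the largest multiplicity of a root of $\Psi_D$.

Let $\mathfrak c\subset\overline{\mathbb F}_2^\times$ be a finite set stable under squaring and inversion. Given a finitely generated $\mathbb Z_2$-module with an automorphism $g$, its *$\mathfrak c$-part* is the summand on which the eigenvalues of $g$ modulo $2$ lie in $\mathfrak c$. Taking $\mathfrak c$-parts is exact. We write $s$ for the part of $g$ of odd order. It is a limit of powers of $g$, and its eigenvalues are Teichmüller lifts $[\omega]$.

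Borrowing a word from [MR], we call a prime $P\notin S$ *silent* for $\mathfrak c$ if no $\omega^{\deg P}$ with $\omega\in\mathfrak c$ is an eigenvalue of $\mathrm{Frob}_P$ on $E[2]$.

## 2. Relations among the zeros

**Theorem 2.1.** *Assume (H). For every $k\ge1$ there is $c>0$ such that the proportion of $D\in\mathcal H_N^*$ having a relation of length at most $k$ is $O((\log N)^{-c})$.*

*Proof.* Lemma 7.1 discards a proportion $O(\mathcal L^{-c})$ of the family. For the remaining $D$, Lemma 8.1 reduces the problem to two kinds of relations, and Proposition 8.2 bounds the contribution of each kind. ∎

Comeau-Lapointe [CL] computed the one-level density of this family for Fourier support in $(-1,1)$. He deduced that at least 12.5% of the twists have analytic rank zero and at least 37.5% have analytic rank one. Theorem 2.1 raises both proportions to 50%, and it controls all the other zeros as well (Section 9).

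As far as we know, conclusions about all the zeros in this family were previously available only as $q\to\infty$. In that limit, Katz [Ka] determined the average analytic rank over $\mathbb F_q(t)$ and over $\overline{\mathbb F}_q(t)$, Kowalski [Ko] gave quantitative rank bounds, and Cha, Fiorilli and Jouve [CFJ] proved generic linear independence of the zeros. Ellenberg and Landesman [EL] treat Selmer ranks by letting $N\to\infty$ first and $q\to\infty$ afterwards.

For fixed $q$, Koymans, Pagano and Shusterman [KPS] and Shen [Sh] proved central non-vanishing for 100% of quadratic Dirichlet $L$-functions. Over $\mathbb Q$, see [Sm] for $2^\infty$-Selmer groups and [OA] for Goldfeld's conjecture.

The idea of isolating the $j$-th $2$-adic digit by differencing over a $j$-dimensional cube of twists is Smith's [Sm]. Its implementation by repeated Cauchy–Schwarz appears in [KPS], where it is also credited to Smith. Interpolating twists over a group ring is in the spirit of [KN]. We apply these ideas to the whole Frobenius matrix, together with its quadratic form. We can reach every zero because the order of $2$ modulo a typical odd integer is much smaller than that integer. This makes the pieces of cohomology we need small compared with the largest prime factors of $D$.

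## 3. Duality

Fix $\mathfrak c$ as in Section 1.3. Let $D^0=D_0P_1^0\cdots P_K^0\in\mathcal H_N^*$, where the $P_i^0$ are silent primes of distinct degrees, all at least $y$. Let $\Sigma$ consist of $S$ and the primes dividing $D_0$.

Let $\mathcal P_i$ be the set of monic primes $P\notin\Sigma$ which have the same degree and the same class in $S_3$ as $P_i^0$, and for which $PP_i^0$ is a local square at every $v\in\Sigma$. We call
$$\mathcal B=\{D_0P_1\cdots P_K:P_i\in\mathcal P_i\}$$
a *box*. Let $U$ be the complement in $\mathbb P^1$ of $\Sigma$ and of all the $\mathcal P_i$.

Let $R=\mathbb Z_2[e_P]/(e_P^2-1)$, with one variable for each $P\in\bigcup\mathcal P_i$. This is a local ring. Let $I$ be the ideal generated by the $e_P-1$. For $P\in\mathcal P_i$, let $\chi_P$ be the $\mathbb F_2$-valued character attached to $\sqrt{PP_i^0}$.

Put $T=T_2E_{D^0}$, and let $\mathcal T$ be the twist of $T\otimes R$ by $\prod e_P^{\chi_P}$. It is a tame sheaf on $U$, with an alternating Weil pairing $\langle\ ,\ \rangle$. Each $D\in\mathcal B$ defines a map $R\to\mathbb Z_2$, sending $e_P$ to $-1$ if $P\mid D$ and to $1$ otherwise. This map specializes $\mathcal T$ to $T_2E_D$.

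The form $Q(x_1,x_2)=x_1^2+x_1x_2+x_2^2$ on $E[2]$ extends to an invariant quadratic form on $\mathcal T/2$. Its polarization is the Weil pairing.

**Base points.** At each point $b$ of $\overline{\mathbb P}^1\setminus\overline U$, take the tangential base point given by tame Puiseux series in $t-b$ (in $1/t$ at infinity). Let $\Pi$ be the tame fundamental groupoid of $\overline U$ on these base points. A choice of compatible roots of unity gives a generator $\gamma_b$ of each inertia group $I_b$, and identifies $\mathbb Z_2(1)$ with $\mathbb Z_2$.

The arithmetic Frobenius $F$ permutes the base points and acts on $\Pi$ and on the stalks. It acts on cochains by $(gu)(\sigma)=Fu(F^{-1}\sigma)$.

At each $b$ we choose a square root of each $PP_i^0$. This identifies $\mathcal T_b$ with $T_b\otimes R$ and makes $\chi_P$ a cocycle on $\Pi$. For all the $b$ above one place $v\in\Sigma$ we use a single square root in the completion at $v$. Above $\Sigma$, therefore, both $F$ and $I_b$ act on $T_b\otimes R$ through the first factor.

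**Cochains.** Our conventions, for a path $\sigma$ from $b'$ to $b$, are
$$u(\sigma\tau)=u(\sigma)+\sigma u(\tau)\ \text{ for cocycles},\qquad dc(\sigma)=\sigma c_{b'}-c_b,\qquad (u\cup w)(\sigma,\tau)=\langle u(\sigma),\sigma w(\tau)\rangle.$$
For pro-$2$ coefficients, $H^1(\Pi,\cdot)$ is the étale cohomology of $\overline U$ and $H^2(\Pi,\cdot)=0$.

By Kummer theory, the values of a scalar $1$-cocycle on the $\gamma_b$ have sum zero and are otherwise arbitrary. They all vanish only for a coboundary. So for a scalar $2$-cocycle we may define
$$\int d\varphi=\sum_b\varphi(\gamma_b).$$
Viewing the scalars as $R(1)$, the change in this integral under $g$ is $\sum_b\big(q\varphi(\gamma_b^{1/q})-\varphi(\gamma_b)\big)$. This depends only on the restrictions of $d\varphi$ to the $I_b$. In particular,
$$\int \text{ is $g$-invariant on $2$-cocycles that vanish on every } I_b.\tag{3.1}$$

Let $Z$ be the $\mathfrak c$-part of the module of $1$-cocycles $Z^1(\Pi,\mathcal T)$. Let $C$ and $\mathcal D$ be the $\mathfrak c$-parts of $\bigoplus_{b\mid\Sigma}T_b$ and $\bigoplus_{b\mid\Sigma}Z^1(I_b,T_b)$. Write $\partial$ for restriction to the inertia groups, and put $B(u,w)=\int u\cup w$.

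**Lemma 3.1 (Duality).**

1. *Elements of $Z$ vanish on $I_b$ for $b\nmid\Sigma$. There are exact sequences of free $R$-modules, compatible with $g$ and with base change,*
$$0\to C\otimes R\xrightarrow{d}Z\to H\to0,\qquad 0\to\Lambda\to Z\xrightarrow{\partial}\mathcal D\otimes R\to0.$$
*Here $H$ and $\Lambda$ are the $\mathfrak c$-parts of $H^1(\overline U,\mathcal T)$ and $H^1_c(\overline U,\mathcal T)$.*
2. *The differences $B(u,w)-B(w,u)$ and $B(gu,gw)-B(u,w)$ are bilinear forms in $(\partial u,\partial w)$. The value $B(dc,w)$ is a bilinear form in $(c,\partial w)$. Modulo $2$, $B(u,u)$ is a quadratic form in $\partial u$. All four forms are defined over $\mathbb Z_2$.*
3. *$B$ induces a perfect pairing $\Lambda\times H\to R$.*

*Proof.* For a silent prime $P$, the modules $\bigoplus_{b\mid P}\mathcal T_b$ and $\bigoplus_{b\mid P}Z^1(I_b,\mathcal T_b)$ have zero $\mathfrak c$-part, as one sees modulo the maximal ideal of $R$.

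Since $E[2]$ has no geometric invariants and $H^2=0$, the module $H^1(\overline U,\mathcal T)$ is free and commutes with base change. Compactly supported cohomology is cohomology relative to the $I_b$. Hence $\ker\partial=H^1_c$, and $\operatorname{coker}\partial$ embeds in $H_c^2$, which is zero by (H). This proves (1).

Up to sign, $u\cup w-w\cup u$ is the coboundary of $\sigma\mapsto\langle u(\sigma),w(\sigma)\rangle$. Also $dc\cup w=d(c\cup w)$, and $u\cup u\equiv d(Q\circ u)\pmod 2$. With the formula preceding (3.1), these identities give (2).

Part (3) is Poincaré duality, which may be checked modulo the maximal ideal. It respects $\mathfrak c$-parts because $\mathfrak c^{-1}=\mathfrak c$. ∎

## 4. Equidistribution of Frobenius

A subscript $0$ on these modules and on $B$ and $g$ denotes reduction modulo $I$. By (1.2) and silence, $H_0$ has rank $r\le\mu|\mathfrak c|$.

Choose dual bases of $H_0$ and $\Lambda_0$. The Gram matrix $J$ of $B_0$ on $\Lambda_0$ is also the matrix of $\Lambda_0\to H_0$. By Lemma 3.1 it is symmetric with even diagonal, so $J=\beta+\beta^T$. Averaging over the group $\langle s\rangle$, which has odd order, we take $\beta$ to be $s$-invariant.

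Let $\mathfrak X$ be the module of $s$-equivariant skew-symmetric matrices $H_0\to\Lambda_0$. Its rank is at most $r\mu$.

Let $\mathfrak a$ be a proper ideal of a $\mathbb Z_2$-flat quotient $R'$ of $R$. Let $\Gamma(\mathfrak a)$ be the group of automorphisms $h\equiv1\pmod{\mathfrak a}$ of $Z_0\otimes R'$ which preserve $B_0$, commute with $s$, and satisfy $hd=d$ and $\partial h=\partial$. These are the maps $1+Y$, where $Y:H_0\to\mathfrak a\Lambda_0$ is equivariant and
$$Y+Y^T+Y^TJY=0.$$
The Cayley transform
$$X=Y(1+\beta Y)^{-1},\qquad Y=(1-X\beta)^{-1}X\tag{4.1}$$
identifies $\Gamma(\mathfrak a)$ with $\mathfrak a\mathfrak X$. On $\Lambda_0\otimes R'$ we have
$$h=1+YJ=(1-X\beta)^{-1}(1+X\beta^T).\tag{4.2}$$

A *frame* is an isomorphism $\psi:Z_0\otimes R\to Z$ which reduces to the identity modulo $I$ and respects $B$, $d$, $\partial$ and $s$.

**Lemma 4.1.** *Frames exist, and so they form a torsor under the compact group $\Gamma(I)$.*

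*Proof.* Extend a basis of $dC$ to a basis of $Z_0$. Lift each $dc$ to $dc$. Lift the remaining basis vectors without changing $\partial$, which is possible because $\partial$ is onto. Averaging over $\langle s\rangle$ gives an isomorphism $\psi_1$ that respects $d$, $\partial$ and $s$.

By Lemma 3.1(2), $\psi_1^*B-B_0$ is a symmetric $s$-invariant form on $H_0\otimes R$. Its values lie in $I$, and its diagonal lies in $2R\cap I=2I$. It therefore equals $\Delta+\Delta^T$ for an invariant matrix $\Delta$ with entries in $I$.

Solve $Y+Y^T\beta Y=\Delta$ by successive approximation. Then $\psi_1(1+Y)^{-1}$ is a frame. ∎

By Lemma 3.1(2), $h=\psi^{-1}g\psi g_0^{-1}$ lies in $\Gamma(I)$. Let $X\in I\mathfrak X$ be its Cayley transform. Specializing at $D\in\mathcal B$ gives $h_D\in\Gamma(2\mathbb Z_2)$ and $X_D\in2\mathfrak X$. By (1.1), the eigenvalues of $\Theta_D$ with residue in $\mathfrak c$ are those of $h_Dg_0$ on the quadratic space
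$$V=(\Lambda_0\otimes\mathbb Q_2)/\ker J.$$

We now make three random choices. The square roots of the $PP_i^0$ at the places of $\Sigma$ are uniform and independent. Given these, $\psi$ is Haar distributed. Finally, $D$ is uniform in $\mathcal B$.

**Theorem 4.2.** *The total variation distance between the law of $X_D$ in $2\mathfrak X/2^{K+1}\mathfrak X$ and the uniform law is $O(\mathcal E)$, where*
$$\mathcal E=N^2\,4^{|\Sigma|+Kr\mu}\,q^{-y/2^{K+1}}.$$

*Proof.* The group has at most $2^{Kr\mu}$ characters. Each nontrivial one has the form $X\mapsto\exp(2\pi i\langle\xi,X\rangle/2^{j+1})$, where $1\le j\le K$ and $\xi\in\bigwedge^2H_0$ is $s$-invariant and nonzero modulo $2$. Sum the bound of Proposition 5.1 over these characters. ∎

## 5. Contribution of one character

**Proposition 5.1.** *For $\xi$ and $j$ as above,*
$$\big|\mathbb E\exp(2\pi i\langle\xi,X_D\rangle/2^{j+1})\big|^{2^j}\ll N^2\,4^{|\Sigma|}\,2^{2^jr}q^{-y/2}.$$

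*Proof.* Let $\mathcal K$ be obtained from $\mathbb F_q(t)$ by adjoining $E[2]$ and the square roots of the finite primes in $\Sigma$. Its degree $n_{\mathcal K}$ is at most $6\cdot2^{|\Sigma|}$. By quadratic reciprocity, $\mathcal P_i$ consists of the primes outside $\Sigma$ of a given degree $n_i$ with a given Frobenius class in $\mathcal K$, and it is not empty.

We may assume that the right side of the proposition is small. The Chebotarev theorem with Weil's error term then gives
$$|\mathcal P_i|\gg q^{n_i}/(n_in_{\mathcal K}).\tag{5.1}$$

**Step 1: the cube.** Apply Cauchy–Schwarz once in each of $P_1,\dots,P_j$. This introduces independent copies $P_1',\dots,P_j'$. It bounds the left side by the mean of our character evaluated at the alternating sum of $X_D$ over the $2^j$ vertices of the resulting cube. By (5.1), cubes with some $P_i=P_i'$ are negligible.

For any other cube, put $R'=\mathbb Z_2[e_1,\dots,e_{j-1}]/(e_i^2-1)$ and $\overline R=R'/2$. Define two maps $R\to R'$, denoted by superscripts $\pm$, by
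$$e_{P_i}\mapsto-e_i,\ \ e_{P_i'}\mapsto e_i\quad(i<j),\qquad e_{P_j}\mapsto\mp1,\ \ e_{P_j'}\mapsto\pm1,\qquad e_{P_i}\mapsto-1\quad(i>j).$$
All other variables go to $1$. The vertices of the cube are obtained by further setting each $e_i=\pm1$.

The two maps agree modulo $2$. So $h^-=(1+2W)h^+$, where $W \bmod 2$ lies in $\mathfrak X\otimes\overline R$. Thus $Y^--Y^+=2W(1+JY^+)$, and (4.1) gives
$$(X^--X^+)/2\equiv(1-X^+\beta)\,W\,(1-X^+\beta)^T\pmod2.$$

Let $\lambda:\overline R\to\mathbb F_2$ be the coefficient of $\prod_{i<j}(1+e_i)$ in the basis of monomials in the $1+e_i$. The pairing $(x,x')\mapsto\lambda(xx')$ is perfect. Use $\psi^+$ to identify $Z_0\otimes R'$ with $Z^+$, and put
$$\overline Z=Z^+/2,\qquad \overline H=H^+/2,\qquad \mathcal M=\mathcal T^+/2.$$
The contribution of the cube is then
$$(-1)^{\lambda\langle a,W\rangle}.\tag{5.2}$$
Here $a\in\bigwedge^2\overline H$ is the transform of $\xi$ by the invertible matrix $(1-X^+\beta)^T$. It is nonzero and $s$-invariant.

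Let the *data* consist of the primes $P_1,\dots,P_K,P_1',\dots,P_{j-1}'$, their chosen square roots, and $\psi^+$. The data determine $a$.

The map $+$ sends $I$ onto the maximal ideal $\mathfrak m$ of $R'$, and $\Gamma(I)\to\Gamma(\mathfrak m)$ is onto by (4.1). So $\psi^+$ is Haar distributed among all structure-preserving isomorphisms that reduce to the identity modulo $\mathfrak m$. In particular, its law depends neither on $P_j'$ nor on the square roots chosen for $P_j'$. We condition on the data from now on.

**Step 2: we may assume $ga=a$.** For $X_1\in\mathfrak X\otimes R$, compose $\psi$ with the element of $\Gamma(I)$ whose Cayley transform is $(1-e_{P_j'})X_1$. This preserves the data and the Haar measure. Modulo $2$, it replaces $W$ by $W+X_1+gX_1g^{-1}$. Hence it multiplies (5.2) by $(-1)^{\lambda\langle a+g^{-1}a,X_1\rangle}$.

Since $a+g^{-1}a$ is $s$-invariant, the mean of (5.2) is zero unless $ga=a$.

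Assume that $ga=a$, and lift $a$ to $\tilde a\in\overline Z\otimes\overline Z$. By the description of the kernel of $\overline Z\otimes\overline Z\to\bigwedge^2\overline H$, we can write
$$\tilde a+g\tilde a=\sum_i t_i\,z_i\otimes z_i+\sum_i dc_i\otimes z_i',\tag{5.3}$$
with $t_i\in\overline R$, $z_i,z_i'\in\overline Z$ and $c_i\in C\otimes\overline R$.

Next choose cochains $\varphi_{u,w}:\Pi\to\overline R$, bilinear in $u,w\in\overline Z$, such that
$$d\varphi_{u,w}=u\cup w,\qquad\varphi_{u,u}=Q\circ u,\qquad\varphi_{u,w}|_{I_b}=0\quad(b\nmid\Sigma).$$
To construct them, order a basis. For basis vectors $u<w$, take any primitive of $u\cup w$ and correct it by a scalar cocycle to meet the last condition. Then put $\varphi_{w,u}(\sigma)=\varphi_{u,w}(\sigma)+\langle u(\sigma),w(\sigma)\rangle$.

All these choices are made in terms of the data alone.

**Step 3: a Massey product.** The sheaves $\mathcal T^\pm$ have the same stalks. Their actions of $\Pi$ differ by $(-1)^\chi$, where $\chi=\chi_{P_j}+\chi_{P_j'}$. Their actions of $F$ differ by $(-1)^\nu$, where $\nu$ is a $0$-cochain that vanishes above $\Sigma$. We have $g\chi=\chi+d\nu$.

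The isometry $\iota=\psi^-(\psi^+)^{-1}:Z^+\to Z^-$ is the identity on cochains modulo $2$. Write $\iota u=u-2v_u$. The cochain $v_u$ vanishes on every $I_b$. The cocycle condition, the identity $\iota d=d$ and the definition of $W$ give, modulo $2$,
$$dv_u=\chi\cup u,\qquad v_{dc}=\chi\cup c,\qquad Wgu=v_{gu}+gv_u+\nu\cup gu.\tag{5.4}$$
Define a bilinear form on $\overline Z$ by
$$\mathbf m(u,w)=\int(v_u\cup w+\chi\cup\varphi_{u,w}).$$
The integrand is a cocycle, and it vanishes on every $I_b$.

We claim that $\mathbf m(u,u)=0$. Lift $u$ to $Z^+$ and put $v=v_u$. For composable $\sigma,\tau$, write $x=\chi(\sigma)\in\{0,1\}$ and
$$u_1=u(\sigma),\quad u_2=\sigma u(\tau),\quad v_1=v(\sigma),\quad v_2=\sigma v(\tau),\quad v_3=v_2+x(u_2-2v_2).$$
Then $v(\sigma\tau)=v_1+v_3$ and $(\iota u\cup\iota u)(\sigma,\tau)=\langle u_1-2v_1,u_2-2v_3\rangle$. With $n(\sigma)=\langle u(\sigma),v(\sigma)\rangle$, expanding gives
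$$(\iota u\cup\iota u-u\cup u)(\sigma,\tau)+2\big(n(\sigma\tau)-n(\sigma)-n(\tau)\big)=4\big(\langle v_1,v_3\rangle-\langle v_1,u_2\rangle-x\langle u_2,v_2\rangle\big).$$
The left side has integral zero, because $\iota$ is an isometry and $n$ vanishes on inertia. Divide by $4$, reduce modulo $2$, and add
$$d(Q\circ v)(\sigma,\tau)=\langle v_1,v_3\rangle+x\langle u_2,v_2\rangle+xQ(u_2),$$
which also has integral zero. The result is $v\cup u+\chi\cup(Q\circ u)$. This proves the claim.

Now apply (3.1) to the integrand of $\mathbf m(u,w)$ and use (5.4). We obtain
$$B(Wgu,gw)=\mathbf m(u,w)+\mathbf m(gu,gw)+\int\chi\cup(g\varphi_{u,w}+\varphi_{gu,gw}).$$
The terms involving $\nu$ have dropped out because their sum is $\int d(\nu\cup g\varphi_{u,w})=0$.

Evaluate this identity on $\tilde a$. Use (5.3), the claim, and $\mathbf m(dc,w)=\int\chi\cup(c\cup w+\varphi_{dc,w})$. This gives
$$\lambda\langle a,W\rangle=\int\chi\cup\vartheta,\qquad \vartheta=\lambda\Big(g\varphi_{\tilde a}+\varphi_{\tilde a}+\sum t_i\,Q\circ z_i+\sum c_i\cup z_i'\Big).\tag{5.5}$$
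Here $\vartheta:\Pi\to\mathbb F_2$ is a cocycle determined by the data. It vanishes on $I_b$ for $b\nmid\Sigma$.

Suppose that $\sum_{b\mid v}\vartheta(\gamma_b)=1$ for some $v\in\Sigma$. Changing the square root chosen for $P_j'$ at $v$ adds $d\mathbf 1_v$ to $\chi$, and so changes the sign of (5.2). In this case the mean is zero.

Otherwise the vector $(\vartheta(\gamma_b))_{b\mid\Sigma}$ lies in the image of $g+1$. Changing a preimage at $\infty$, we can make the sum of its entries zero. Hence
$$\vartheta=(g+1)\vartheta_1+d\eta,$$
where $\eta$ is a $0$-cochain and $\vartheta_1$ is a cocycle vanishing on $I_b$ for $b\nmid\Sigma$. By (3.1), $\int\chi\cup(g+1)\vartheta_1=0$. Therefore
$$\lambda\langle a,W\rangle=\sum_b\chi(\gamma_b)\eta(b)=\eta(P_j)+\eta(P_j'),\qquad\text{where }\ \eta(P)=\sum_{b\mid P}\eta(b).\tag{5.6}$$

**Step 4: $\eta(P)$ is a Frobenius symbol.** Put $\varphi=\lambda\varphi_{\tilde a}+\vartheta_1$, and write $\tilde a=\sum u_i\otimes w_i$.

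Let $\mathcal Y_b$ be the set of $\overline R$-linear maps $x:\overline Z\to\mathcal M_b$ such that $x(dc)=c_b$ for all $c$. It has $2^{2^jr}$ elements. Paths act by $(\sigma\cdot x)(u)=\sigma x(u)+u(\sigma)$, and Frobenius acts by $F\cdot x=Fxg^{-1}$. Lift these actions to $\mathcal Y_b\times\mathbb F_2$ by
$$\sigma(x,z)=\Big(\sigma\cdot x,\ z+\varphi(\sigma)+\lambda\sum\langle u_i(\sigma),\sigma x(w_i)\rangle\Big),$$
$$F(x,z)=\big(F\cdot x,\ z+\eta(Fb)+\kappa(F\cdot x)\big),$$
where
$$\kappa(x)=\lambda\Big(\sum t_iQ(x(z_i))+\sum\langle x(dc_i),x(z_i')\rangle\Big).$$

The first formula is an action because $d\varphi=\lambda\sum u_i\cup w_i$. By (5.3) and (5.5), replacing $(\varphi,\tilde a)$ by $(g\varphi,g\tilde a)$ changes its second coordinate by $d\eta(\sigma)+\kappa(\sigma\cdot x)+\kappa(x)$. This is exactly the identity $F\circ\sigma=(F\sigma)\circ F$. We have therefore defined a tame finite cover of $U$ over $\mathbb F_q$.

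Let $\varrho$ be the representation of $\pi_1(U)$ on the complex functions on a fibre that are odd under $z\mapsto z+1$. It has dimension $2^{2^jr}$. It is unramified outside $\Sigma$ and the $P_i,P_i'$ with $i<j$, which is a set of total degree $O(N)$.

Let $P\in\mathcal P_j$ and $b\mid P$. Since $P$ is silent, the only fixed point of $F^{\deg P}$ on $\mathcal Y_b=\operatorname{Hom}(\overline H,\mathcal M_b)$ is $0$. As $\kappa(0)=0$, it follows that
$$\operatorname{tr}\varrho(\mathrm{Frob}_P)=(-1)^{\eta(P)}.\tag{5.7}$$

**Step 5: cancellation.** By (H) and the ramification at the $P_i'$, the image of $\pi_1(\overline U)$ in $GL(\mathcal M)$ is $G=S_3\times(\mathbb Z/2)^{j-1}$. This group spans $\operatorname{End}_{\overline R}(\mathcal M)$ over $\mathbb F_2$. Also $H^1(G,E[2])=0$, because the normal subgroup of order $3$ has no invariants.

Let $\pi'$ be the kernel of $\pi_1(\overline U)\to G$. Evaluation of cocycles gives a homomorphism $\pi'\to\operatorname{Hom}_{\overline R}(\overline H,\mathcal M)$, whose image is stable under $\operatorname{End}_{\overline R}(\mathcal M)$. If the image were proper, Nakayama's lemma would give a nonzero class in $H^1(\overline U,E[2])$ vanishing on $\pi'$. Such a class would come from $H^1(G,E[2])=0$. So the homomorphism is onto.

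The commutator of $\sigma,\tau\in\pi'$ fixes $x$ and translates $z$ by
$$\lambda\sum_i\big(\langle u_i(\sigma),w_i(\tau)\rangle+\langle u_i(\tau),w_i(\sigma)\rangle\big).$$
Choose a basis of $\overline H$, and two of its vectors whose wedge has a nonzero coefficient in $a$. By surjectivity, we can choose $\sigma$ to be supported on the first and $\tau$ on the second, with values that make this translation equal to $1$.

This commutator acts as $-1$ in $\varrho$. It acts trivially on $\mathcal K$, which is abelian over the $2$-division field. Hence $\varrho\otimes\varrho'$ has no geometric invariants for any representation $\varrho'$ of the Galois group of $\mathcal K$.

Expand the indicator function of $\mathcal P_j$ in characters of this group, and apply Weil's Riemann hypothesis to the tame Artin representations $\varrho\otimes\varrho'$. With (5.7), this gives
$$\sum_{P\in\mathcal P_j}(-1)^{\eta(P)}\ll n_{\mathcal K}\,2^{2^jr}Nq^{n_j/2}.$$
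By (5.1) and (5.6), the mean of (5.2) over $P_j'$ satisfies the required bound. ∎

## 6. Relations in a box

Theorem 4.2 determines only $K$ digits of Frobenius, so we need to measure neighbourhoods of hypersurfaces. Part (1) of the next lemma is a form of a theorem of Oesterlé [Oe].

**Lemma 6.1.** *Let the $\mathcal O_i$ be finitely many unramified extensions of $\mathbb Z_2$, of degrees $f_i$. Let the $x_i$ be independent Haar random vectors over the $\mathcal O_i$. Let $\Phi$ be a nonzero polynomial over $\overline{\mathbb Q}_2$, of degree at most $\Delta$, in at most $j$ distinct Galois conjugates of each $x_i$. The probability that the class of $(x_i)$ modulo $2^K$ contains a zero of $\Phi$ is*

1. *at most $\Delta2^{-K}$;*
2. *at most $K\Delta\sum_i2^{-f_i/j}$, if $2^K>\Delta$.*

*Proof.* Regard the conjugates as independent variables. Scale $\Phi$ so that its largest coefficient is a unit, and let $\delta(\Phi)$ be the degree of its reduction $\overline\Phi$. If $\delta(\Phi)=0$, then $\Phi$ has no integral zero.

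Revealing the first digit $a$ replaces $\Phi(x)$ by $\Phi(a+2x)$. By Taylor expansion, the new value of $\delta$ is at most the multiplicity of $\overline\Phi$ at $a$.

In coordinates over $\mathbb F_2$, the conjugates are independent linear forms, so degrees and multiplicities may be computed in those coordinates. A nonzero polynomial of degree $\delta$ has mean multiplicity at most $\delta/2$ on $\mathbb F_2^n$, by the Schwartz–Zippel lemma with multiplicities [DKSS]. So the mean of $\delta$ after $K$ digits is at most $\Delta2^{-K}$. This proves (1).

For (2), note that any $j$ classes modulo $f_i$ leave a cyclic gap of length at least $f_i/j$. After replacing $x_i$ by a conjugate, the variables therefore reduce to powers $x_i^{2^e}$ with $0\le e\le f_i-f_i/j$.

Let $m_0$ be the generic multiplicity of $\overline\Phi$ along the image of this polynomial map. The multiplicity is at least $m_0$ at every point of the image, so $m_0\le\delta/2$ by the bound on the mean.

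Some Hasse derivative of order $m_0$ pulls back to a nonzero polynomial, whose degree in $x_i$ is at most $\Delta2^{f_i-f_i/j}$. It vanishes with probability at most $\Delta\sum2^{-f_i/j}$. Outside this event, $\delta$ is at least halved. After $K$ halvings it is zero. ∎

**Proposition 6.2.** *Let $\omega_1,\dots,\omega_j$ be roots of $\Psi_{D^0}$, where $j\le2k$, and let $\mathfrak c$ consist of the conjugates of the $\omega_i^{\pm1}$. Put $\Delta=4k\mu^{4k+1}$. The proportion of $D\in\mathcal B$ having a relation with residues $\omega_1,\dots,\omega_j$ is*

1. *at most $\Delta2^{-K}+O(\mathcal E)$;*
2. *at most $2kK\Delta2^{-f/4k}+O(\mathcal E)$, if $2^K>\Delta$ and every $\omega_i$ has degree at least $f$.*

*Proof.* A subscript $\omega$ will denote the $[\omega]$-eigenspace of $s$. Over $\overline{\mathbb Q}_2$, the centralizer of $s$ in $SO(V)$ is
$$\mathbf G=SO(V_1)\times\prod_{\{\omega,\omega^{-1}\},\ \omega\ne1}GL(V_\omega).$$
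The differential $X\mapsto XJ$ of (4.2) maps $\mathfrak X\otimes\mathbb Q_2$ onto its Lie algebra. So the image of $\Gamma(2\mathbb Z_2)$ is Zariski dense in $\mathbf G$.

Label the eigenvalues of an element of $\mathbf Gg_0$ as in Section 1.2, with the forced ones lying in $V_1$. Call a tuple of labels from $V_{\omega_1},\dots,V_{\omega_j}$ *trivial* if each $\alpha_i$ occurs as often as $\alpha_i^{-1}$. The number $n_0$ of trivial tuples is constant on $\mathbf Gg_0$.

Let $n$ be the largest power of $2$ not exceeding $2\mu^j$, and put
$$\mathbf T(X)=\bigotimes_{i=1}^j\big([\omega_i]^{-1}hg_0\mid V_{\omega_i}\big).$$
The eigenvalue $1$ of $\mathbf T^n$ always has multiplicity at least $n_0$. Equality holds generically, since the $\alpha_i$ can be chosen multiplicatively independent in $\mathbf Gg_0$.

A relation with residues $\omega_i$ gives a nontrivial tuple whose eigenvalue under $\mathbf T$ is a root of unity with residue $1$. This root of unity has $2$-power order and degree at most $\mu^j$ over $\mathbb Q_2^{\rm ur}$, so its order divides $n$. The multiplicity then exceeds $n_0$.

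Put $\varpi=\prod_i\det(1-X\beta\mid\Lambda_{0,\omega_i})$, which is a unit. Let $\Phi(X)$ be the coefficient of $z^{n_0}$ in $\det\big(z-\varpi^n(\mathbf T^n-1)\big)$. By (4.2), it is a polynomial of degree at most $nj\mu\cdot\mu^j\le\Delta$. It is not identically zero, and it vanishes at $X_D$ whenever $D$ has such a relation.

Finally, $\mathfrak X$ is a direct sum of free modules over the unramified rings $\mathbb Z_2[[\omega]+[\omega]^{-1}]$, which act through $s+s^{-1}$. The degree of each ring is at least half the degree of $\omega$. The block of $X$ belonging to $\omega_i$ is linear in a single Galois conjugate of the coordinates of one summand. Apply Lemma 6.1 to $X/2$, and then Theorem 4.2. ∎

## 7. The sieve

Put
$$\rho=3^{-2k-2},\qquad\delta=\frac{\rho}{100k},\qquad K(y)=\Big\lfloor\frac\rho4\log\frac Ny\Big\rfloor.$$
Fix $A\ge10$, depending only on $k$, such that $2^{K(N/\mathcal L^A)}>4k\mathcal L^{16k+4}$ for large $N$.

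**Lemma 7.1.** *All but a proportion $O(\mathcal L^{-c})$ of $D\in\mathcal H_N^*$ have the following properties, which depend only on the type of $D$.*

1. *$D$ has at most $\mathcal L^3$ prime factors, and $\mu\le\mathcal L^4$.*
2. *The prime factors of degree at least $\sqrt N$ have distinct degrees.*
3. *For each $y\in\{\sqrt N,N/\mathcal L^A\}$ and $0\le e\le2k$, at least $K(y)$ prime factors $P$ have $\deg P\ge y$, $v_3(\deg P)=e$ and Frobenius of order $3$ in $S_3$.*
4. *Every root of $\Psi_D$ has degree at most $N/\mathcal L^{3A}$.*
5. *At most $N^\delta$ distinct roots of $\Psi_D$ have degree at most $\mathcal L^{6k+1}$.*

*Proof.* A given polynomial of degree $n$ divides $D$ with probability $O(q^{-n})$. So $D$ has on average $O(1/n)$ prime factors of degree $n$, and $O(1/n^2)$ pairs of them. This gives (2).

It also shows that $\sum_{P\mid D}2^{v_2(\deg P)}$ has mean $O(\mathcal L^2)$. The roots of the factor at $P$ in (1.2) satisfy $\omega^{3\deg P}=1$ and have multiplicity at most $2^{v_2(\deg P)+1}$. Markov's inequality gives (1).

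For (3), let $w$ be multiplicative with $0\le w\le1$. Summing the inequality $Nw(D)\le\sum_{P\mid D}\deg(P)\,w(D/P)$ over $D$ gives
$$\mathbb E\,w(D)\ll\frac1N\prod_{\deg P\le N}\Big(1+\frac{w(P)}{q^{\deg P}}\Big)\ll\exp\Big(-\sum_{\deg P\le N}\frac{1-w(P)}{q^{\deg P}}\Big).\tag{7.1}$$
Take $w=1/2$ on the primes described in (3), and $w=1$ on the others. By (H) and the Chebotarev theorem, the sum of $q^{-\deg P}$ over those primes is at least $\rho\log(N/y)-O(1)$. So (3) fails with probability $\ll2^{K(y)}(N/y)^{-\rho/2}\le(N/y)^{-\rho/4}$.

For (4), we use the familiar reason that Carmichael's function is usually small [EPS]. If $\omega^{3n}=1$, the degree of $\omega$ is at most the exponent of $(\mathbb Z/3n)^\times$. So only degrees $n\ge N/(3\mathcal L^{3A})$ matter.

Fix a finite set of primes $\ell$ with $\sum(\log\ell)/4\ell>3A+1$. Apply the analogue of (7.1) for integers [HT, Theorem 01] in each of the $O(\log\mathcal L)$ relevant dyadic ranges. It shows that all but a proportion $O(\mathcal L^{-c})$ of the integers $n$ have at least $(\log\mathcal L)/4\ell$ prime factors congruent to $1$ modulo $\ell$, for each of these $\ell$. For such $n$, the exponent is at most
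$$3n\prod_\ell\ell^{\,1-(\log\mathcal L)/4\ell}\ll N/\mathcal L^{3A+1}.$$
Summing $1/n$ over the other $n$ gives (4).

For (5), let $\mathcal Q$ be the set of odd primes modulo which $2$ has order at most $\mathcal L^{6k+1}$. Since $2^e-1$ has fewer than $e$ prime factors, $|\mathcal Q|\le\mathcal L^{12k+2}$. Let $n_{\mathcal Q}$ be the largest divisor of $n$ composed of primes in $\mathcal Q$. Then
$$\sum_{n\le N}\frac{(\log n_{\mathcal Q})^2}{n}\ll\mathcal L\Big(\sum_{\ell\in\mathcal Q}\frac{\log\ell}\ell\Big)^2+\mathcal L\sum_{\ell\in\mathcal Q}\frac{\log^2\ell}\ell\ll\mathcal L(\log\mathcal L)^2.$$
Outside a set of probability $O((\log\mathcal L)^2/\mathcal L)$, we therefore have $(\deg P)_{\mathcal Q}\le N^{\delta/2}$ for all $P\mid D$. The number of roots in (5) is at most $O(1)+3\sum_{P\mid D}(\deg P)_{\mathcal Q}$, which by (1) is at most $N^\delta$. ∎

## 8. Contribution of the small and the large residues

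Fix a type satisfying Lemma 7.1. Call a relation *small* if all its residues have degree at most $\mathcal L^{6k+1}$. Call it *large* if they all have degree greater than $\mathcal L^2$.

**Lemma 8.1.** *If $D$ has a relation of length at most $k$, then it has a small or a large relation of length at most $2k$.*

*Proof.* Suppose that the given relation is not small, so that it involves an eigenvalue $\alpha$ whose residue has degree greater than $\mathcal L^{6k+1}$.

An eigenvalue whose residue has degree $f$ has degree at most $\mu f$ over $\mathbb Q_2$. So the eigenvalues in the relation whose residues have degree at most $\mathcal L^2$ generate a field of degree at most $\mathcal L^{6k}$. The residue of $\alpha$ has more than $2k$ conjugates over this field.

Choose an automorphism $\sigma$ that fixes this field and moves the residue of $\alpha$ away from all residues of the relation and their inverses. It permutes the pairs $\{\alpha_i,\alpha_i^{-1}\}$, so it carries the relation to another relation. The difference of the two is nonzero, since it involves $\sigma\alpha$. The eigenvalues in the fixed field cancel, so the difference is large. ∎

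**Proposition 8.2.** *Among the $D$ of the given type, the proportion having a small or a large relation of length at most $2k$ is $O(N^{-\rho/20})$.*

*Proof.* Fix the residues $\omega_1,\dots,\omega_j$, and let $\mathfrak c$ be as in Proposition 6.2.

Consider a prime with Frobenius of order $3$ and $v_3(\deg P)=e$. It fails to be silent only if some $\omega_i^{\deg P}$ has order $3$. In that case the order of $\omega_i$ has $3$-adic valuation $e+1$. Since $j\le2k$, there is a value $0\le e\le2k$ for which all such primes are silent.

For either value of $y$, Lemma 7.1(2) and (3) supply $K=K(y)$ silent prime factors of degree at least $y$, each of whose degrees occurs only once in the type. Fix the product $D_0$ of the other factors, and the local square classes of these $K$ primes at $\Sigma$. This partitions the polynomials of the given type into boxes. In each box,
$$|\Sigma|\ll\mathcal L^3,\qquad r\le\mathcal L^4|\mathfrak c|,\qquad\Delta\le4k\mathcal L^{16k+4}.$$

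*Small relations.* Take $y=\sqrt N$. Then $Kr\mu\le\mathcal L^{O(1)}$ and $y/2^K\ge N^{2/5}$, so $\mathcal E\le\exp(-N^{1/3})$. By Lemma 7.1(5) there are $O(N^{2k\delta})$ choices of residues. Proposition 6.2(1) bounds their total contribution by
$$\mathcal L^{O(1)}N^{\rho/50}N^{-\rho(\log2)/8}\ll N^{-\rho/20}.$$

*Large relations.* Take $y=N/\mathcal L^A$. Lemma 7.1(4) gives $Kr\mu\ll N\mathcal L^{9-3A}$, while $y/2^K\ge N\mathcal L^{-2A}$. Since $A\ge10$, we again have $\mathcal E\le\exp(-N^{1/3})$. The choice of $A$ ensures that $2^K>\Delta$. There are $O(N^{2k})$ choices of residues. Proposition 6.2(2) bounds their total contribution by
$$N^{2k}\mathcal L^{O(1)}2^{-\mathcal L^2/4k}\ll N^{-1}.\qquad∎$$

## 9. Geometric rank and the Tate conjecture

Fix $k\ge2$, and suppose that $D$ has no relation of length at most $k$. By Theorem 2.1, this holds for 100% of $D\in\mathcal H_N^*$ as $N\to\infty$.

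**Corollary 9.1.** *All zeros of $L(E_D,u)$ are simple. Over $\mathbb F_{q^n}(t)$, the Mordell–Weil rank and the analytic rank of $E_D$ both equal $r_+$ if $n$ is odd, and both equal $r_++r_-$ if $n$ is even. The Tate–Shafarevich group is finite over each of these fields, and*
$$\operatorname{rank}E_D(\overline{\mathbb F}_q(t))=r_++r_-\le2.$$

*Proof.* A multiple zero would give a relation of length at most $2$. Since no $\alpha_i$ is a root of unity, the analytic ranks are as stated.

The rank is at most the analytic rank, and equality implies that the Tate–Shafarevich group is finite, by theorems of Tate and Milne (see [Ul]). Equality holds for every elliptic curve of analytic rank one over a global function field [Qi].

Apply these results to $E_D$ and to its twist by a non-square constant, whose $L$-function is $L(E_D,-u)$. Their ranks are $r_+$ and $r_-$. This gives the required lower bounds for every $n$. ∎

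**Corollary 9.2.** *Let $\mathcal X_D$ be the minimal elliptic surface of $E_D$. The Tate conjecture holds for $\mathcal X_D^k$, in every codimension and over every finite extension of $\mathbb F_q$.*

*Proof.* The surface has no cohomology in odd degree. By Corollary 9.1 and the Shioda–Tate formula, the orthogonal complement $H_{\rm tr}$ of the divisor classes in $H^2(\overline{\mathcal X}_D,\overline{\mathbb Q}_\ell(1))$ has exactly the eigenvalues $\alpha_i^{\pm1}$. By the Künneth formula, it suffices to treat Tate classes in $H_{\rm tr}^{\otimes j}$ for $j\le k$.

There is no relation of length at most $k$. So these classes are spanned by products, in some order, of tensors $e_\alpha\otimes e_{1/\alpha}$ of eigenvectors. Each such tensor is a multiple of the projector onto a simple eigenline of Frobenius. That projector is a polynomial in Frobenius, hence a linear combination of graphs of morphisms. ∎

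**Remark 1.** In the setting of [CL], where $E$ has a prime of multiplicative reduction, each sign $\epsilon_D$ occurs for half of the family. Under (H), Corollary 9.1 then shows that half of the twists have rank zero and half have rank one, both analytically and algebraically.

**Remark 2.** Theorem 2.1 concerns relations of bounded length, so it falls short of full linear independence of the angles. The argument is $2$-adic, and it does not enlarge the support in the one-level density. Hypothesis (H) is essential to our proof: a curve with a rational point of order $2$ has no primes that are silent for the residue $1$.
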